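\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,fullpage,enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{remark*}{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\diag}{diag}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\Qb}{\overline{\QQ}}
\newcommand{\Qab}{\QQ^{\mathrm{ab}}}
\newcommand{\Qp}{\QQ_p}
\newcommand{\Zp}{\ZZ_p}
\newcommand{\Af}{\mathbf{A}_{\mathrm{f}}}
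\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\LAs}{L^{\mathrm{imp}}_{\mathrm{As}}}
\newcommand{\LpAs}{L^{\mathrm{imp}}_{p,\mathrm{As}}}
\newcommand{\stbt}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\title{On the factorisation of $p$-adic Asai $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ be a $p$-ordinary non-CM newform of weight $k\ge2$ and level prime to $p$, and let $F$ be a real quadratic field in which $p\ge 5$ splits. We prove that the $p$-adic Asai $L$-function of the base change of $f$ to $F$ is the product of the $p$-adic symmetric square $L$-function of $f$ and a Kubota--Leopoldt $L$-function. There are no critical values at which to compare the two sides. We also express the $p$-adic Asai $L$-function as a limit of sums over CM points on compact Hirzebruch--Zagier curves.
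\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

When a Galois representation splits as a direct sum, its complex $L$-function splits as a product, and the same is expected of its $p$-adic $L$-function. This ``$p$-adic Artin formalism'' follows from interpolation if the sum has enough critical values. If it has none, its $p$-adic $L$-function is defined by deformation into a family in which the splitting is lost, and the factorisation becomes a serious problem. Gross \cite{Gro80} solved it for the Katz $L$-function of an imaginary quadratic field, and Dasgupta \cite{Das16} for the Rankin square of a modular form. The corresponding problem for triple products is studied in \cite{BS25}.

This paper treats the Asai representation of the base change $\Pi$ of a newform $f$ to a quadratic field $F$, which is the sum of $\Sym^2f$ and a character. For imaginary $F$ there are critical values, and the factorisation is discussed in \cite{LW20}. For real $F$ there are none. Here the $p$-adic $L$-function was constructed by Grossi, Loeffler and Zerbes \cite{GLZa}, by moving $\Pi$ to non-parallel weights. Its poles, after removal of an Euler factor, are studied in \cite{LZ25}, and Das and Pal \cite{DP25} consider algebraic analogues of the factorisation for twisted triple products. To our knowledge the factorisation itself has remained open. Our main result, Theorem~\ref{thm:main}, proves it:
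\[
 \LpAs(\Pi)(\sigma)=c\cdot P(\sigma)\cdot L_p(\Sym^2f)(\sigma x^{k-1})\cdot\zeta_p(\eta)(\sigma).
\]
Here $\sigma$ runs over the characters of $\Zp^\times$, the constant $c$ is algebraic and non-zero, $\eta$ is the product of the characters of $f$ and of $F$, and $P$ is the product of bad Euler factors which also occurs in the complex identity.

The main new ingredient is Theorem~\ref{thm:padic}. The $p$-adic $L$-function is a pairing between an Eisenstein family and a class in the coherent $H^1$ of a Hilbert modular surface. We represent this class by \emph{compact} Hirzebruch--Zagier curves, apply a high power of a Hecke operator at a prime above $p$, and intersect with the modular curve. In the limit only the ordinary intersection points contribute, much as in the trace formulae of Reich--Monsky and Fujiwara. At suitable $\sigma$ the resulting sum is asymptotic to the $p$-adic logarithm of a unit in an abelian number field. We compute the complex logarithm of the same unit by an unfolding argument modelled on Zagier's \cite{Zag75,Zag77}.

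The idea of comparing the two logarithms of a unit is that of Gross and Dasgupta. However, we need no Euler system, syntomic regulator or Hida family. Nor do we compute any period: the unknown constant does not depend on $\sigma$, and the strong six exponentials theorem then forces it to be algebraic.

\begin{remark*}
We assume that $p$ splits in $F$ and that $f$ is ordinary, as in \cite{GLZa}. The construction there requires $k\ge3$. We give a form of it which includes $k=2$, so that elliptic curves are covered.
\end{remark*}

\section{Preliminaries}

Throughout, $p\ge5$ is a prime, and we fix embeddings of $\Qb$ into $\CC$ and $\Qb_p$. For a Dirichlet character $\chi$, we write $G(\chi)$ for its Gauss sum, and $\widehat\chi$ for the adelic character taking a uniformiser at a good prime $\ell$ to $\chi(\ell)$.

\subsection{The form $f$ and its base change}

Let $F\subset\RR$ be a real quadratic field, with discriminant $\Delta$, character $\varepsilon_F$ and conjugation $a\mapsto a'$. We suppose $p=\fp\fp'$ is split, where $\fp$ is given by our embedding. Thus $\sqrt\Delta\in\Zp^\times$.

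Let $f$ be a non-CM newform of weight $k\ge2$, level prime to $p$ and character $\chi_f$, whose coefficient $a_p$ is a $p$-adic unit. Let $\alpha,\beta$ be the roots of its Hecke polynomial at $p$, with $\alpha$ the unit, and let $\alpha_\circ,\beta_\circ$ be their quotients by $p^{(k-1)/2}$. Let $\eta$ be the primitive character attached to $\chi_f\varepsilon_F$, and $N_\eta$ its conductor. Then $\eta(-1)=(-1)^k$ and $\eta(p)=\alpha_\circ\beta_\circ$.

A newform of weight $\ge2$ is never its own twist by the even character $\varepsilon_F$, so the unitary base change $\Pi$ of $f$ is cuspidal. Let $\fN$ be its conductor, and write $\fN\cap\ZZ=M\ZZ$. For $\chi$ of $p$-power conductor, the imprimitive Asai $L$-function is
\begin{equation}\label{eq:cx}
\begin{aligned}
 \LAs(\Pi,\chi,s)&=L_{(M)}(\eta^2\chi^2,2s)\sum_{n\ge1}a^\circ_{n\cO_F}(\Pi)\chi(n)n^{-s}\\
 &=\prod_{\ell\mid M}C_\ell(\chi(\ell)\ell^{-s})\cdot L(\Sym^2f\otimes\chi,s+k-1)\,L(\eta\chi,s).
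\end{aligned}
\end{equation}
The $C_\ell$ are polynomials over $\Qb$ with constant term $1$ \cite[\S1.3]{GLZa}. We only use this formula when $\chi^2\ne1$.

\subsection{Characters and units}

Let $\cW$ be the space of $p$-adic characters of $\Zp^\times$, and $x\in\cW$ the identity character. Put $P(\sigma)=\prod_{\ell\mid M}C_\ell(\sigma(\ell)^{-1})$.

\begin{definition}
A \emph{test character} is a character $\sigma=x^j\chi^{-1}$, where $j\in\{0,1\}$, and $\chi$ has conductor $p^n$ with $n\ge2$ and satisfies $\chi(-1)=(-1)^k$.
\end{definition}

Every component of $\cW$ contains infinitely many test characters. So a quotient of two measures on $\Zp^\times$ is determined by its values at them.

Let $\cU=\Qb\otimes_\ZZ\cO_{\Qab}^\times$. The maps $\log|\cdot|$ and $\log_p$ extend to $\Qb$-linear maps $\log_\infty:\cU\to\CC$ and $\log_p:\cU\to\Qb_p$.

\begin{lemma}\label{lem:transc}
\begin{enumerate}[(i)]
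\item The map $\log_\infty$ is injective.
\item Let $\xi_1,\xi_2,\xi_3\in\cU$ be linearly independent, and let $\kappa\in\CC$. If $\kappa\log_\infty\xi_i\in\log_\infty\cU$ for each $i$, then $\kappa$ is algebraic.
\end{enumerate}
\end{lemma}

\begin{proof}
A unit of $\Qab$ of absolute value $1$ is a root of unity. So (i) is Baker's theorem that $\QQ$-independent logarithms of algebraic numbers are $\Qb$-independent.

Let $\widetilde{\mathcal L}$ be the $\Qb$-span of $1$ and the logarithms of algebraic numbers. Roy's strong six exponentials theorem \cite{Roy92} says that if $x_1,x_2$ are $\Qb$-independent, and so are $y_1,y_2,y_3$, then some $x_ay_b$ lies outside $\widetilde{\mathcal L}$. For (ii), take $(x_1,x_2)=(1,\kappa)$ and $y_i=\log_\infty\xi_i$.
\end{proof}

\subsection{The two factors}

By work of Schmidt, Hida and D\k{a}browski--Delbourgo (see \cite[\S\S2.2--2.3]{LZ19}), there is a measure $L_p(\Sym^2f)$ which takes the following algebraic values for $\chi$ as above:
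\begin{equation}\label{eq:sym}
\begin{aligned}
 L_p(\Sym^2f)(x^{k-1}\chi^{-1})&=\frac{\Gamma(k-1)}{\alpha_\circ^{2n}\,G(\chi)}\cdot\frac{L(\Sym^2f\otimes\chi,k-1)}{\pi^{k-1}\langle f,f\rangle},\\
 L_p(\Sym^2f)(x^{k}\chi^{-1})&=\frac{p^{2n}\,\Gamma(k)}{(\alpha_\circ^3\beta_\circ)^{n}\,G(\chi)^2}\cdot\frac{L(\Sym^2f\otimes\chi,k)}{2\pi^{k+1}\langle f,f\rangle}.
\end{aligned}
\end{equation}
On each of the two halves $\sigma(-1)=\pm1$ of $\cW$, this differs from the normalisation of \emph{loc.cit.} by a non-zero constant times $\sigma(b)$, for some $b\in\Zp^\times$. The values \eqref{eq:sym} are non-zero, by the theorem of Jacquet--Shalika and the functional equation.

The Kubota--Leopoldt function is defined on one half of $\cW$ by $\zeta_p(\eta)(x^s\chi^{-1})=L_{(p)}(\eta\chi,s)$, for integers $s\le0$ and any $\chi$ of $p$-power conductor with $\eta\chi(-1)=(-1)^{s+1}$. We extend it to the other half by the functional equation
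\[ \zeta_p(\eta)(\sigma)=G(\eta)\sigma(N_\eta)^{-1}\zeta_p(\eta^{-1})(x\sigma^{-1}). \]
For a test character, put $\rho=\eta\chi$, $N=N_\eta p^n$ and $\zeta_N=e^{2\pi i/N}$, and define elements of $\cU$ by
\[
 \xi(x\chi^{-1})=-\frac{G(\rho)}{N}\sum_{a}\rho^{-1}(a)\otimes(1-\zeta_N^a),\qquad
 \xi(\chi^{-1})=-\frac{1}{\eta(p)^nG(\chi)}\sum_a\rho(a)\otimes(1-\zeta_N^a).
\]
The formulae of Dirichlet and Leopoldt \cite[Theorems 4.9 and 5.18]{Was97} give
\begin{equation}\label{eq:xi}
 \log_p\xi(\sigma)=\zeta_p(\eta)(\sigma),\qquad
 \log_\infty\xi(x\chi^{-1})=L(\eta\chi,1),\qquad
 \log_\infty\xi(\chi^{-1})=\frac{2L'(\eta\chi,0)}{\eta(p)^nG(\chi)}.
\end{equation}

\subsection{Shimura varieties and coefficient sheaves}

Let $G=\operatorname{Res}_{F/\QQ}\GL_2$. Let $Y$ be its Shimura variety of level $K=K_1(\fN)$, and $X$ a smooth projective toroidal compactification, with boundary $D$. These have smooth models over $\Zp$. Let $Y_m$ be the variety of level $K\cap K_0(\fp^m)$, and put $\Gamma_m=\Gamma_1(M)\cap\Gamma_0(p^m)$. We have maps
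\[ \iota:\Gamma_m\backslash\cH\to Y_m,\qquad z\mapsto[(z,z),1], \]
where $\cH$ is the upper half-plane. We suppose these level groups are sufficiently small. If they are not, we pull everything back to level $K_1(\ell\fN)$ for a large prime $\ell$, which multiplies all the pairings below by one constant.

Let $\omega_1,\omega_2$ be the Hodge line bundles, and $\Omega_2$ the summand of the logarithmic cotangent bundle spanned by $dz_2$. We use the line bundle $\cL=(\omega_2\otimes\omega_1^{-1})^{k-2}\otimes\Omega_2$, of weight $(2-k,k)$, with its usual complex basis $(du_2/du_1)^{k-2}dz_2$. We normalise the action of $G(\Af)$ so that sections of $\cL$ are functions on $(\CC-\RR)^2\times G(\Af)$ satisfying
\begin{equation}\label{eq:aut}
 s(hz_1,h'z_2,hg)=j(h,z_1)^{2-k}\det(h)^{k-2}\,j(h',z_2)^k\det(h')^{-1}\,s(z_1,z_2,g)
\end{equation}
for $h\in G(\QQ)$.

Let $\cF$ be the new vector of $\Pi$ which is anti-holomorphic in $z_1$ and holomorphic in $z_2$. The generalised $\Pi$-eigenspace in $H^1(X_{\Qb},\cL(-D))$ is a line, spanned over $\CC$ by the class of $\cF$ (\cite{Har90}; see also \cite[\S3.3]{GLZb}). Let $\nu$ be a basis of it.

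\subsection{Hecke operators}\label{sec:hecke}

Let $d_m=\diag(1,p^m)\in\GL_2(F_\fp)$. Put $T^{(m)}=[Kd_mK]$ and $T=T^{(1)}$. Let $S$ be $p^{2-k}$ times the action of the scalar $p\in F_\fp^\times$. Then $S$ has finite order, $T\nu=a_p\nu$, $S\nu=\chi_f(p)\nu$, and
\begin{equation}\label{eq:rec}
 T\cdot T^{(m)}=T^{(m+1)}+p^{k-1}S\,T^{(m-1)}\qquad(m\ge2).
\end{equation}
Translation by $d_m$ is the map $\pi_2:Y_m\to Y$, $(A,C)\mapsto A/C$, where $C$ is a cyclic subgroup of $A[\fp^m]$ of order $p^m$. The accompanying map $\pi_2^*\cL\to\pi_1^*\cL$, where $\pi_1(A,C)=A$, is induced on $\omega_1^{2-k}$ by the dual isogeny, so it is integral. We use the following standard facts; see \cite[\S\S2.1--2.2]{GLZa} and \cite{TX16}.

\begin{itemize}
\item The zero loci $H_1,H_2\subset X_{\mathbf F_p}$ of the partial Hasse invariants are smooth, disjoint from $D$, and meet transversally. Each pulls back under $\iota$ to the reduced supersingular divisor.
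\item The partial Frobenius $\Fr$ at $\fp$ satisfies $\Fr^*H_1=pH_1$ and $\Fr^*H_2=H_2$. It lifts to the formal completion $\mathfrak X^{\mathrm{ord}}$ of $X$ along the complement of $H_1$.
\item The operator $T$ is an integral cohomological correspondence on $\cL$. Over $\mathfrak X^{\mathrm{ord}}$ we have $T=V+p^{k-1}U$, where $V$ is pullback by $\Fr$, the operator $U$ is integral, and $UV=S$. Modulo $p$, the operator $T$ is pullback by $\Fr$ followed by multiplication by the $(k-2)$-th power of the first partial Hasse invariant.
\end{itemize}

\begin{notation}
Put $Q(T)=1$ if $k\ge3$, and $Q(T)=T^2-(p+1)^2S$ if $k=2$. Write $Q(a_p)$ for its eigenvalue on $\nu$, which is non-zero by the Weil bound.
\end{notation}

\section{Construction of the $p$-adic $L$-function}

Let $\cO$ be the ring of integers of a large finite extension of $\Qp$, with uniformiser $\varpi$.

\subsection{The supersingular locus}

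Let $\cJ\subset\cO_X$ be the ideal of $H_1$, so that $\varpi\in\cJ$. The preimages of $H_1$ under the two projections from the integral model of $Y_1$ agree as sets. Choose $C\ge1$ with $(\pi_2^{-1}\cJ)^C\subset\pi_1^{-1}\cJ$. We call an ideal \emph{admissible} if it has the form
\[ W=\sum_{i=0}^r\varpi^i\cJ^{n_i},\qquad n_r=0,\quad n_i\ge C(n_{i+1}+1). \]
The sheaf $\cL/W\cL$ is an iterated extension of line bundles on $H_1$, so it has no embedded points. For $k\ge3$ the next lemma is the usual contraction argument of higher Hida theory, as in \cite{BP22}.

\begin{lemma}\label{lem:contract}
If $W$ is admissible, then $T$ preserves $W\cL$, and $Q(T)T^m$ is zero on the sheaf $\cL/W\cL$ for large $m$.
\end{lemma}

\begin{proof}
We have $T(\cJ^{Cb}\cL)\subset\cJ^b\cL$ by the choice of $C$. The description of $T$ modulo $p$ gives
\begin{equation}\label{eq:step}
 T(\cJ^a\cL)\subset(\cJ^{a+1},\varpi)\cL\qquad\text{if $a\ge1$ or $k\ge3$}.
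\end{equation}
Since $(\cJ^a,\varpi)\cap\cJ^b=\cJ^a+\varpi\cJ^{b-1}$ for $a\ge b$, it follows that $T$ preserves $W\cL$. Both projections are bijective on points over $H_1$, so $T$ induces a map of sheaves on $\cL/W\cL$ covering the bijection $\Fr$ of $H_1$. If $k\ge3$, then \eqref{eq:step} shows that $T$ is nilpotent on each graded piece of the $\varpi$-adic filtration.

Let $k=2$. By Serre--Tate theory, the deformation space of a geometric point $A$ of $H_1$ is the product of those of $A[\fp^\infty]$ and $A[\fp'^\infty]$. Let $\cL_0$ be the submodule of the completed stalk of $\cL=\Omega_2$ consisting of the forms pulled back from the second factor. A $\fp$-isogeny does not change $A[\fp'^\infty]$, so $T$ acts on these submodules as $p+1$ times pullback by $\Fr$. As $\Fr^2(A)=A/A[\fp]$, we get $Q(T)=0$ on them. The whole stalk is $\cL_0+\cJ\cL$. So \eqref{eq:step} shows, as before, that $T$ is nilpotent modulo $\cL_0+W\cL$, uniformly in $A$.
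\end{proof}

\subsection{Lifting to compact support}

Put $\cL_W=W\cL(-D)/\varpi^r\cL(-D)$. The compactly supported cohomology of $\mathfrak X^{\mathrm{ord}}$ is $H^1_c=\varprojlim_W H^1(X,\cL_W)$. Scale $\nu$ so that it is an eigenvector in $H^1(X_\cO,\cL(-D))$. In the exact sequence
\[ H^0(\cL/W\cL)\to H^1(\cL_W)\to H^1(\cL(-D)/\varpi^r)\to H^1(\cL/W\cL), \]
the outer terms are killed by $Q(T)T^m$ for large $m$. So $Q(T)T^m\nu$ has a lift $\tilde\nu\in H^1(\cL_W)$, and
\begin{equation}\label{eq:lift}
 \nu_W=a_p^{-2m}\,Q(T)T^m\tilde\nu
\end{equation}
does not depend on $\tilde\nu$ or on $m$. These classes are compatible. Hence $\nu_c=Q(a_p)^{-2}(\nu_W)_W\in H^1_c[1/p]$ is a lift of $\nu$, and it is the only one with the same eigenvalues for $T$ and $S$.

Let $\phi$ be an integral $p$-adic modular form of weight $0$ and level $\Gamma_1(M)$. Modulo $\varpi^r$ it has poles of finite order at the supersingular points. So, once $n_{r-1}$ is large, pullback by $\iota$ followed by multiplication by $\phi$ maps $\cL_W$ to $\Omega^1/\varpi^r$ on the compactified modular curve.

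\begin{definition}
Let $\langle\nu,\phi\rangle\in\cO[1/p]$ be the trace of $\phi\cdot\iota^*\nu_c$. We normalise the trace so that it takes the class of a principal part to the sum of its residues.
\end{definition}

\subsection{Families of Eisenstein series}

Katz \cite{Kat76} constructs a measure, valued in $p$-adic modular forms of weight $0$ and level $\Gamma_1(M)$, with
\[ \cE(\sigma)=\sum_{\substack{u,v\ge1\\p\nmid uv}}\sigma(u/v)\,u^{-1}(\zeta_M^u+\zeta_M^{-u})\,q^{uv}. \]

\begin{definition}\label{def:Lp}
The $p$-adic Asai $L$-function of $\Pi$ is the measure
\[ \LpAs(\Pi)(\sigma)=\sigma(M^2\sqrt\Delta)^{-1}\langle\nu,\cE(\sigma)\rangle. \]
\end{definition}

\begin{remark}
The polynomials in $T$ and $S$ given by $T_m=\sum_{i=0}^mV^{m-i}(p^{k-1}U)^i$ satisfy $T_{m+1}\equiv VT_m\bmod p^m$. So $V\nu_c=\alpha\nu_c$, and $\nu_c$ is the Frobenius-equivariant lift, as in \cite[\S5]{GLZb}. In \cite{GLZa} the Eisenstein family is pushed forward along $\iota$, projected to the ordinary part and paired with the $\Pi$-eigenclass. This is adjoint to our pairing. Thus, for $k\ge3$, Definition~\ref{def:Lp} gives the fibre at $\Pi$ of the function in \cite[Theorem D]{GLZa}, up to an elementary normalising factor of the kind described after \eqref{eq:sym}.
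\end{remark}

\section{Compact Hirzebruch--Zagier cycles}

\subsection{Cycles with coefficients}

Let $\cV$ be the $\QQ$-vector space of matrices $\gamma=t+\sqrt\Delta\,\gamma_0$, with $t\in\QQ$ and $\gamma_0\in M_2(\QQ)$ of trace zero. We have $\gamma'\gamma=\det\gamma$. For invertible $\gamma$,
\[ B_\gamma=\{h\in M_2(F):h'\gamma=\gamma h\} \]
is a quaternion algebra over $\QQ$, which is split if and only if $\det\gamma$ is a norm from $F$. We regard
\[ s_\gamma=\frac{j(\gamma,z_1)^{k-2}}{z_2-\gamma z_1} \]
as a principal part along the graph of $\gamma$. Under $h\in B_\gamma^\times$ it is multiplied by $j(h,z_1)^{2-k}j(h',z_2)^k\det(h)^{-1}$. The function $\vartheta(b)=\|\det b\|^{2-k}\widehat\eta(\det b)$ on $B_\gamma^\times(\Af)$ satisfies $\vartheta(hb)=\det(h)^{k-2}\vartheta(b)$, because $\eta(-1)=(-1)^k$. So $\vartheta(b)s_\gamma$ obeys \eqref{eq:aut} for $h\in B_\gamma^\times$.

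\begin{definition}
Suppose $B_\gamma$ is a division algebra, and let $g\in G(\Af)$. Let $Z(\gamma,g)$ be the principal part of $\cL$ obtained by pushing forward $\vartheta(b)s_\gamma$ along $[z,b]\mapsto[(z,\gamma z),bg]$, from a Shimura curve for $B_\gamma^\times$ of small level. A \emph{cycle} is a $\Qb$-linear combination of such principal parts. A cycle on $Y$ is \emph{good at $p$} if it is a combination of $Z(\gamma,g)$ with
\begin{equation}\label{eq:good}
 g_{\fp'}^{-1}\,\gamma\,g_\fp\in p^{\ZZ}\GL_2(\Zp).
\end{equation}
\end{definition}

Translations and traces take cycles to cycles, and Hecke operators away from $p$ preserve goodness at $p$. The Shimura curves are compact, so a cycle $Z$ on $Y$ has a class $[Z]\in H^1(X,\cL(-D))$.

The pullback of a cycle to $(\CC-\RR)^2\times\{g\}$ has the form $\sum n(\gamma,g)s_\gamma$, with $\gamma$ taken up to scalars. We have $n(\gamma,bg)=\vartheta(b)n(\gamma,g)$ for $b\in B_\gamma^\times(\Af)$, and $n(\delta\gamma\delta^{-1},\delta g)=n(\gamma,g)$ for $\delta\in\SL_2(\QQ)$. We put $n(\gamma)=n(\gamma,1)$, and write $\gamma^*$ for the conjugate of $\gamma$ by $\diag(-1,1)$.

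\begin{lemma}\label{lem:cycles}
\begin{enumerate}[(i)]
\item For a cycle on $Y$, the closure of the support is proper over $\cO$, and its special fibre has no component in $H_1$.
\item Each $Z(\gamma,g)$ is defined over $\Qab$. The coefficients of a given cycle lie in a number field, which is abelian in the case of $Z(\gamma,g)$.
\item For a cycle on $Y_m$ we have $n(\gamma^*)=(-1)^kn(\gamma)$.
\item Let the cycle be good at $p$. Fix $\gamma$, the prime-to-$p$ part of $g$, and the valuations of $\det g_\fp$ and $\det g_{\fp'}$. Then $n(\gamma,g)$ is a constant times the indicator function of \eqref{eq:good}.
\end{enumerate}
\end{lemma}

\begin{proof}
Along the graph of $\gamma$, the universal abelian surface has an extra quasi-endomorphism which is conjugate-linear for $F$. It generates with $F$ a division algebra, so the surface has potentially good reduction. It also identifies the $\fp$- and $\fp'$-divisible groups up to isogeny, so the closure meets $H_1$ only in the finite set $H_1\cap H_2$. This proves (i).

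The residue of $s_\gamma$ is the $(k-2)$-th power of the isomorphism between $\omega_1$ and $\omega_2$ induced by this endomorphism. The connected Shimura curves are defined over $\Qab$, together with their universal endomorphisms. The coefficients of $Z(\gamma,g)$ lie in $F(\eta)$. This gives (ii).

For (iii), apply \eqref{eq:aut} to $h=\diag(-1,1)$, which lies in the level group. The automorphy factor is $(-1)^{k-1}$, and $s_\gamma(-z_1,-z_2)=-s_{\gamma^*}(z_1,z_2)$.

In (iv), the coefficient vanishes unless \eqref{eq:good} holds. Two elements satisfying \eqref{eq:good} differ on the right by $G(\Zp)$ and on the left by an element of $B_\gamma^\times(\Qp)$ of unit determinant. The character $\vartheta$ is trivial on such an element.
\end{proof}

\subsection{Intersection with the modular curve}

Let $Z$ be a cycle on $Y_m$. The $\gamma$ which contribute to it on $\cH^2$ have $\det\gamma>0$. For these, $\QQ[\gamma_0]\subset B_\gamma$ is a quadratic field. So either $\gamma$ is hyperbolic, with infinite cyclic stabiliser in $\Gamma_m$, or it is elliptic, with a CM fixed point $z_\gamma\in\cH$. In the second case put $\lambda=j(\gamma,z_\gamma)\in\Qab$. The graph has slope $\bar\lambda/\lambda$ at $z_\gamma$, so its contribution to the residue of $\iota^*Z$ is
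\begin{equation}\label{eq:res}
 c(\gamma)=\frac{n(\gamma)\lambda^{k-2}}{1-\bar\lambda/\lambda}.
\end{equation}

\begin{notation}
For a function $\psi$ on $\Gamma_m\backslash\cH$, put $Z(\psi)=\sum c(\gamma)\psi(z_\gamma)$, a finite sum over the elliptic $\gamma$ modulo scalars and $\Gamma_m$-conjugacy. If $m=0$ and $\phi$ is a $p$-adic modular form of weight $0$, let $Z^{\mathrm{ord}}(\phi)$ be the same sum restricted to the points of ordinary reduction.
\end{notation}

\subsection{Representing the eigenclass}

The Serre duality pairing of $[Z(\gamma,g)]$ with the class of $\overline\cF$ is a non-zero multiple of the period of $g\overline\cF$ against $\widehat\eta\circ\det$ along the graph of $\gamma$. The next result is a form of the comparison of periods in \cite{FH94}.

\begin{proposition}\label{prop:exist}
There is a cycle $Z_0$ on $Y$, good at $p$, along which the period of $\overline\cF$ is non-zero.
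\end{proposition}

\begin{proof}
The $\eta$-twisted Asai $L$-function of $\overline\Pi$ is $\zeta(s)L(\operatorname{Ad}f\otimes\varepsilon_F,s)$, which has a pole at $s=1$. So the period for the split algebra $B_1$ is non-zero for some $g$ \cite{Asa77,Fli88}.

The pair $(\overline\cF,\widehat\eta)$ defines a cusp form on the special orthogonal group of $(\cV,\det)$. Its theta lifts to $\SL_2$ are holomorphic modular forms $\sum b(a)q^a$ of weight $k$, in which $b(a)$ is a combination of the periods with $\det\gamma=a$ \cite{Oda77,FM06}. For a suitable Schwartz function we obtain a lift $\theta$ with $b(1)\ne0$.

Suppose all the periods for division algebras vanish. Then every lift is supported on norms from $F$. Let $\ell$ be a prime inert in $F$ and prime to the level. The form $T_\ell\theta$ is then supported on exponents with odd valuation at $\ell$ and even valuation at all other inert primes. So the non-zero $T_\ell\theta$ are linearly independent, and hence almost all of them vanish. This gives a newform of weight $k$ equal to its twist by $\varepsilon_F$, which is impossible.

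So some period for a division algebra is non-zero. As a function of the $p$-component of $g$, it is a multiple of the spherical matrix coefficient of $\overline\Pi_\fp$ at $g_{\fp'}^{-1}\gamma g_\fp$, times a character, by uniqueness of invariant pairings. So it is non-zero for some $g$ satisfying \eqref{eq:good}.
\end{proof}

By strong multiplicity one, there is a Hecke operator $\tau$ away from $p$, with algebraic coefficients, which projects onto the generalised $\Pi$-eigenspace in each of the following finite-dimensional spaces: $H^1(X,\cL(-D))$; the cusp forms of the same type and level as $\cF$; and, if $k=2$, both $H^2_c(Y(\CC),\CC)$ and the functions on the set of cusps. On the last space $\tau$ is zero. We include in $\tau$ the idempotent for the central character of $\Pi$.

\begin{notation}
From now on $Z$ is the multiple of $\tau^2Z_0$ with $[Z]=\nu$, and $Z_m=d_m\cdot Z$.
\end{notation}

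Thus $Z$ is good at $p$, and $SZ=\chi_f(p)Z$. The cycle $Z_m$ lives on $Y_m$, and its trace to $Y$ is $T^{(m)}Z$. After multiplying $\nu$ by a power of $p$, we may suppose that $Z$ is integral and that $[Z]=\nu$ holds over $\cO$.

\section{The $p$-adic intersection formula}

\subsection{Vanishing of the supersingular terms}

\begin{theorem}\label{thm:padic}
For every $p$-adic modular form $\phi$ of weight $0$ and level $\Gamma_1(M)$,
\[ Q(a_p)^2\,\langle\nu,\phi\rangle=\lim_{m\to\infty}a_p^{-m}\,\bigl(Q(T)^2T^mZ\bigr)^{\mathrm{ord}}(\phi). \]
\end{theorem}

\begin{proof}
We take $\phi$ integral and work modulo a fixed power $\varpi^r$. Put $Z'_m=Q(T)^2T^mZ$. Call a local function a \emph{denominator} if it vanishes identically on no component of the special fibre or of $H_1$. By Lemma~\ref{lem:cycles}(i), all our principal parts are locally fractions with such denominators.

\emph{Step 1: the class of $Z'_m$.} Let $W$ be admissible. Near $H_1$, the operator $T$ on principal parts is computed by applying $T$ to a local meromorphic representative. Such a representative is regular at the generic points of $H_1$. By Lemma~\ref{lem:contract}, for large $m$ the principal part $Q(T)T^mZ$ is locally a fraction whose numerator lies in $W\cL$ at these generic points. The numerator then lies in $W\cL$, since $\cL/W\cL$ has no embedded points. For the same reason the fraction is unique modulo $W\cL$. So it defines a class in $H^1(\cL_W)$ lifting $Q(T)T^m\nu$, compatibly with $T$. By \eqref{eq:lift}, the class of $Z'_m$ is $a_p^m\nu_W$ for large $m$. Hence
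\begin{equation}\label{eq:sumres}
 Q(a_p)^2a_p^m\langle\nu,\phi\rangle\equiv\sum_y\operatorname{Res}_y\bigl(\phi\cdot\iota^*Z'_m\bigr)\pmod{\varpi^r}.
\end{equation}
Here $y$ runs over the points of the special fibre of the modular curve, and we use the representatives just described. For ordinary $y$, the term is the reduction of the sum of the residues in the disc above $y$. So the ordinary terms add up to $(Z'_m)^{\mathrm{ord}}(\phi)$.

\emph{Step 2: a bound for the denominators.} Over $\mathfrak X^{\mathrm{ord}}$ we have $T=V+p^{k-1}U$ and $UV=S$. So, modulo $\varpi^r$, the principal part $Z'_m$ is a combination of terms $V^aU^bZ$ with $b\le r$ and $m-2r\le a\le m+4$. The finitely many $U^bZ$ are killed by the $e$-th power of the ideal of a curve $\Sigma$ in the special fibre, where $\Sigma$ has no component in $H_1$, and neither $e$ nor $\Sigma$ depends on $m$.

Let $y$ be supersingular, and let $g_a$ lift a local equation of $(\Fr^a)^*\Sigma$ at $\iota(y)$. Then $g=\prod_ag_a^e$ is a denominator. It kills $Z'_m$ off $H_1$, and therefore also at $\iota(y)$. So $Z'_m$ is represented there by $b/g$, with $b$ a section of $\cL_W$.

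The point $\Fr^a(\iota(y))$ lies in the finite set $H_1\cap H_2$. Let $t_1,t_2$ be local equations of $H_1,H_2$ there. The equation of $\Sigma$ has the form $(\text{unit})\,t_2^i+t_1h$, with $i$ bounded. Pulling back by $\Fr^a\circ\,\iota$ turns $t_2$ into a uniformiser and $t_1$ into an element of order $p^a$. So $\iota^*g_a$ has order $i$ modulo $\varpi$ once $p^a>i$. Hence the order of $\iota^*g$ modulo $\varpi$ is at most some $B$ independent of $m$ and $W$. It follows that $1/\iota^*g$ has a pole of order at most $rB$ modulo $\varpi^r$.

\emph{Step 3.} Choose $n_{r-1}$ so large that the sections of $\cL_W$ pull back to sections vanishing at $y$ to order at least $rB$ plus the order of the pole of $\phi$. Then $\phi\cdot\iota^*(b/g)$ is regular at $y$ for all large $m$. So the supersingular terms in \eqref{eq:sumres} vanish.
\end{proof}

\subsection{Cyclic isogenies}

\begin{corollary}\label{cor:padic}
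Suppose $\alpha^{-m}(T^{(m)}Z)^{\mathrm{ord}}(\phi)$ tends to a limit $\ell$. Then
\[ \ell=\frac{1-\beta/(p\alpha)}{1-\beta/\alpha}\,\langle\nu,\phi\rangle. \]
\end{corollary}

\begin{proof}
Let $a^{(m)}$ be the eigenvalue of $T^{(m)}$ on $\nu$. Then $\alpha^{-m}a^{(m)}$ tends to the displayed fraction. By \eqref{eq:rec}, $T^{(m)}$ is congruent modulo $p^r$ to a $\ZZ[S]$-combination of powers $T^i$ with $i\ge m-2r-2$. So Theorem~\ref{thm:padic} gives
\[ \bigl(Q(T)^2T^{(m)}Z\bigr)^{\mathrm{ord}}(\phi)-Q(a_p)^2a^{(m)}\langle\nu,\phi\rangle\longrightarrow0. \]
On the other hand, \eqref{eq:rec} shows that replacing $Z$ by $TZ$ multiplies $\ell$ by $\alpha+\beta=a_p$. So $\alpha^{-m}$ times the first term tends to $Q(a_p)^2\ell$.
\end{proof}

\section{The complex intersection formula}

Write $z=x+iy$ and $d\mu=y^{-2}dx\,dy$ in this section. Let $\cF_m$ be the translate of $\cF$ by $d_m$, in the normalisation of \eqref{eq:aut}, viewed as a function on $\cH^2$.

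\subsection{Harmonic functions}

\begin{proposition}\label{prop:complex}
There is a constant $\kappa_1\in\CC^\times$ with the following property. Let $m\ge0$, and let $\psi$ be a harmonic function on $\Gamma_m\backslash\cH$ which is $O(y)$ at each cusp and satisfies $\psi(-\bar z)=(-1)^k\psi(z)$. Then
\[ Z_m(\psi)=\kappa_1\int_{\Gamma_m\backslash\cH}\cF_m(z,z)\,\psi(z)\,y^k\,d\mu. \]
\end{proposition}

\begin{proof}[Proof for $k\ge3$]
As in \cite{Zag75}, we attach to a cycle the series
\[ \sum_\gamma n(\gamma)K_\gamma,\qquad K_\gamma(z_1,z_2)=\frac{\det(\gamma)^{k-1}}{j(\gamma,\bar z_1)^k(z_2-\gamma\bar z_1)^k}. \]
This construction is $G(\Af)$-equivariant, since $y_1^{k-2}K_\gamma\,d\bar z_1$ transforms in the same way as $s_\gamma$. By the reproducing formula, $K_\gamma$ is a constant times the integral of the Bergman kernel of $\cH^2$ along the graph of $\gamma$. So the series is the integral, over a compact curve, of the Poincar\'e series of the Bergman kernel. It therefore converges absolutely, and its pairing with a cusp form is a non-zero constant times the period.

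The orbit of a compact set lies in a region $y_1y_2\le\mathrm{const}$ at each cusp. Comparison with the integral over this region shows that $y^k\sum|n(\gamma)K_\gamma(z,z)|$ is $O(y^{2-k}\log y)$ at the cusps. The same estimate off the diagonal shows that the series is a cusp form. By the choice of $Z$, the series for $Z$ is a non-zero multiple of $\cF$, and that for $Z_m$ is the same multiple of $\cF_m$.

The estimate allows us to unfold the integral into a sum over the $\Gamma_m$-classes of $\gamma$. Let $\gamma$ be elliptic, scaled over $\RR$ to have determinant $1$. Let $w$ be the disc coordinate centred at $z_\gamma$, and $r=|w|^2$. Then $y^kK_\gamma(z,z)=(2i)^{-k}(1-r)^k(\bar\lambda-\lambda r)^{-k}$. By the mean value property, the class contributes
\[
 n(\gamma)\psi(z_\gamma)\,\frac{4\pi}{(2i)^k}\int_0^1\frac{(1-r)^{k-2}\,dr}{(\bar\lambda-\lambda r)^k}
 =-\frac{4\pi}{(2i)^k(k-1)}\,c(\gamma)\psi(z_\gamma).
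\]

It remains to show that the hyperbolic terms for $\gamma$ and $\gamma^*$ have sum zero. In the second we substitute $z\mapsto-\bar z$; the two signs $(-1)^k$, from $\psi$ and from Lemma~\ref{lem:cycles}(iii), cancel. We then conjugate $\gamma$ to $\diag(a,d)$, with $ad>0$. The sum becomes a multiple of
\[ \int_{1\le y\le y_0}\Bigl(\frac{y^k}{(dz-a\bar z)^k}+\frac{y^k}{(az-d\bar z)^k}\Bigr)\psi\,d\mu, \]
where $z\mapsto y_0z$ generates the stabiliser. The bracket depends only on $\theta=\arg z$, and is invariant under $\theta\mapsto\pi-\theta$. The mean of the harmonic function $\psi$ along the ray of angle $\theta$ is an affine function of $\theta$. So we may replace $\psi$ by a constant. The integral over $x\in\RR$ of each term is then zero.
\end{proof}

\begin{proof}[Proof for $k=2$]
Now $Z$ is a compact divisor with complex coefficients. Its class in $H^2_c(Y(\CC),\CC)$ lies in the $\Pi$-part and has type $(1,1)$. So it is represented by a cusp form $\Theta=\Theta_1+\Theta_2$, where $\Theta_1$ is a multiple of $\cF\,d\bar z_1\wedge dz_2$ and $\Theta_2$ has type $dz_1\wedge d\bar z_2$. We have $\Theta_1\ne0$ by Proposition~\ref{prop:exist}. The reflection $R(z_1,z_2)=(-\bar z_1,-\bar z_2)$ preserves $Z_m$, so $\Theta_2=-R^*\Theta_1$, and likewise for the translates by $d_m$.

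Integrating the Fourier expansions gives a rapidly decreasing function $g_1$ with $dd^cg_1=\Theta$ near the cusps. By the $\partial\bar\partial$-lemma on $X(\CC)$, there is a function $g_0$ with $dd^cg_0=\delta_Z-\Theta+dd^cg_1$. It is pluriharmonic near $D$, hence constant on each connected component of $D$. So $g=g_0-g_1$ satisfies $dd^cg=\delta_Z-\Theta$ and has a limit at each cusp. We make this construction for $\tau Z_0$ and then apply $\tau$, which kills these limits. This gives such a $g$ for $Z$ which tends to zero at all the cusps, exponentially along the modular curves.

Translate by $d_m$, pull back by $\iota$, and apply Green's formula. This gives
\[ \sum n(\gamma)\psi(z_\gamma)=\int\psi\,\iota^*(d_m\Theta)=2\int\psi\,\iota^*(d_m\Theta_1). \]
Since $n(\gamma)=c(\gamma)+c(\gamma^*)$, the left side is $2Z_m(\psi)$.
\end{proof}

\subsection{The zeta integral}

Let $\sigma=x^j\chi^{-1}$ be a test character. Let $\Phi=\Phi^p\Phi_p$ be the Schwartz function on $\Af^2$ in which $\Phi^p$ is the characteristic function of the integral vectors congruent to $(0,1)$ modulo $M$, and $\Phi_p(c,d)=\chi(c)\chi(p^nd)$ is supported on $\Zp^\times\times p^{-n}\Zp^\times$. Put
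\[
 E^\Phi(z,s)=\frac{\Gamma(s)}{\pi^s}\sum_{(c,d)\in\QQ^2}\frac{\Phi(c,d)\,y^s}{|cz+d|^{2s}},\qquad
 E_\sigma(z)=\frac{\sigma(M^2)}{G(\chi)}\,E^\Phi(z,j).
\]
These functions are $\Gamma_{2n}$-invariant. Poisson summation in $d$ gives
\begin{equation}\label{eq:fourier}
 E_\sigma(z)=\sum_{\substack{u,v\ge1\\p\nmid uv}}\sigma(u/v)\,u^{-1}(\zeta_M^u+\zeta_M^{-u})\bigl(q^{uv}+(-1)^k\bar q^{\,uv}\bigr).
\end{equation}
So $E_\sigma$ satisfies the hypotheses of Proposition~\ref{prop:complex}.

\begin{proposition}\label{prop:zeta}
There is a constant $\kappa\in\CC^\times$ such that, for all test characters $\sigma$ and all $m\ge2n$,
\[ \tfrac12Z_m(E_\sigma)=\kappa\,\alpha^m\bigl(1-(\beta/\alpha)^{m+1-2n}\bigr)\,\Lambda(\sigma)\,\log_\infty\xi(\sigma), \]
where $\Lambda(\sigma)=\sigma(M^2\sqrt\Delta)\,P(\sigma)\,L_p(\Sym^2f)(\sigma x^{k-1})\in\Qb$.
\end{proposition}

\begin{proof}
We omit non-zero factors which are independent of $m$, $\chi$ and $s$. Asai's unfolding \cite{Asa77,Fli88} gives
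\[
 \int_{\Gamma_m\backslash\cH}\cF_m(z,z)E^\Phi(z,s)y^k\,d\mu
 =p^m\cdot p^{m(k-2)/2}\prod_v\int_{N\backslash\GL_2(\QQ_v)}W_v(g)\Phi_v((0,1)g)\,\widehat\chi_v(\det g)|\det g|^s\,dg.
\]
The two powers of $p$ come from the index of $\Gamma_m$ and from the passage to the unitary normalisation. The function $\Phi_\infty$ is the Gaussian. The Whittaker functions are taken for the additive character $a\mapsto\mathbf e(-\operatorname{Tr}(a/\sqrt\Delta))$, where $\mathbf e$ is the standard character of $\mathbf A/\QQ$. The finite places $v\ne p$ contribute $\LAs(\Pi,\chi,s)$, and the infinite place contributes $\Delta^{s/2}(2\pi)^{-2s}\Gamma(s)\Gamma(s+k-1)$.

At $p$ we have $W_p(g)=W_\fp(gd_m)W_{\fp'}(g)$, with both factors spherical. Write $g=t\stbt y0c1$, so that $dg=|y|^{-1}d^\times t\,d^\times y\,dc$. The support of $\Phi_p$ forces $t\in p^{-n}\Zp^\times$ and $c=p^nc_0$ with $c_0\in\Zp^\times$. The integral over $t$ gives $p^{2ns}(\alpha_\circ\beta_\circ)^{-2n}$, and $W_{\fp'}$ forces $y\in\Zp$. Moreover
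\[ \stbt y0c{p^m}\in\stbt1{y/c}01\diag(yp^m/c,\,c)\GL_2(\Zp). \]
So the integral over $c$ is that of $\chi(c_0)$ against the additive character at $y/c$. This Gauss sum vanishes unless $y$ is a unit. For unit $y$, its product with $\widehat\chi_p(y)=\chi(y)^{-1}$ is $p^{-2n}\chi(\sqrt\Delta)^{-1}G(\chi^{-1})$. The remaining factor is
\[ W_\fp\bigl(\diag(p^{m-n},p^n)\bigr)=(\alpha_\circ\beta_\circ)^np^{n-m/2}\,\frac{\alpha_\circ^{m+1-2n}-\beta_\circ^{m+1-2n}}{\alpha_\circ-\beta_\circ}. \]
Since $G(\chi)G(\chi^{-1})=(-1)^kp^n$, the whole integral is
\[
 \alpha^m\bigl(1-(\beta/\alpha)^{m+1-2n}\bigr)\,\frac{\Delta^{s/2}}{\chi(\sqrt\Delta)\,G(\chi)}\Bigl(\frac{p^{2s}}{\alpha_\circ^3\beta_\circ}\Bigr)^{n}\,\frac{\Gamma(s)\Gamma(s+k-1)}{(2\pi)^{2s}}\,\LAs(\Pi,\chi,s).
\]
Put $s=j$, multiply by $\sigma(M^2)/G(\chi)$, and use \eqref{eq:cx}, \eqref{eq:sym} and \eqref{eq:xi}. At $s=0$ the pole of $\Gamma(s)$ cancels the zero of $L(\eta\chi,s)$. For both values of $j$ we obtain the right side of the proposition, with $\frac12\pi^{k-1}\langle f,f\rangle$ in place of $\kappa$. Now apply Proposition~\ref{prop:complex}.
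\end{proof}

\section{Siegel units at CM points}

We fix a test character $\sigma=x^j\chi^{-1}$, with $\chi$ of conductor $p^n$.

\subsection{The limit formulae}

\begin{lemma}\label{lem:siegel}
There is an element $u_\sigma=\sum e_i\otimes u_i$, where $e_i\in\Qb$ and the $u_i$ are modular units of level $\Gamma_{2n}$ defined over $\Qab$, with the following properties.
\begin{enumerate}[(i)]
\item We have $2\log|u_\sigma|=E_\sigma$.
\item We have $\sum_{a\bmod p}u_\sigma(z+a/p)=0$, in additive notation.
\item The values of the $u_i$ at CM points are algebraic units.
\item We have $\log_pu_\sigma=\cE(\sigma)$ at each point with good ordinary reduction whose subgroup of order $p^{2n}$ is multiplicative.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Psi$ be $\Phi$ if $j=0$, and its symplectic Fourier transform if $j=1$. Then $E^\Phi(z,j)=E^\Psi(z,0)$. The function $\Psi$ is $\Gamma_{2n}$-invariant. Its factor $\Psi_p$ is supported where the first coordinate is a unit, and transforms under $\Zp^\times$ by $\chi^{\pm2}$.

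Let $R$ be a period of $\Psi$. By Kronecker's second limit formula, $E^\Psi(z,0)=-\sum_v\Psi(Rv)\log|g_v(z)|^2$, where $v$ runs over $(\QQ/\ZZ)^2$ and the $g_v$ are the Siegel units \cite{KL81}. Let $u_\sigma$ be the corresponding combination of the $g_v$, scaled so that (i) holds. It is $\Gamma_{2n}$-invariant, so it can be written in terms of norms to that level. Each $v$ which occurs has non-zero first coordinate, so the leading coefficient of $g_v$ is a root of unity. By \eqref{eq:fourier}, the formal logarithm of the $q$-expansion of $u_\sigma$ is $\cE(\sigma)$. This involves no power $q^a$ with $p\mid a$, which gives (ii).

If the order of $v$ is not a prime power, then $g_v$ is a unit over $\ZZ[j(z)]$ \cite[Chapter 2]{KL81}. All our $v$ have order divisible by $p$. Choose a prime $\ell\ne p$ with $\chi(\ell)^2\ne1$, and apply the relation $g_{\ell v}=\prod_{\ell t=0}g_{v+t}$, valid up to roots of unity, to the $v$ of $p$-power order. It expresses $\chi(\ell)^{\mp2}-1$ times their contribution in terms of the $g_{v+t}$ with $t\ne0$. This gives (iii).

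Part (iv) is Katz's $p$-adic limit formula \cite{Kat76}; we recall the argument. Let $\mathcal D$ be the difference of the two sides, viewed on the ordinary locus. Then $d\mathcal D$ is a rigid form with zero $q$-expansion, so $\mathcal D$ is constant on each residue disc. Let $\varphi$ be a sufficiently divisible power of the Frobenius lift, of degree $p^e$. Each $u_i^{p^e}/\varphi^*u_i$ is congruent to $1$, so $p^e\mathcal D-\varphi^*\mathcal D$ is a rigid function. Its $q$-expansion is zero, so it vanishes. Every residue disc is periodic under $\varphi$, and therefore $\mathcal D=0$.
\end{proof}

\subsection{Units in abelian fields}

For $m\ge2n$, put $w_m=Z_m(u_\sigma)=\sum c(\gamma)\,u_\sigma(z_\gamma)\in\Qb\otimes\Qb^\times$.

\begin{proposition}\label{prop:unit}
We have $w_m\in\cU$ and $\log_\infty w_m=\frac12Z_m(E_\sigma)$.
\end{proposition}

\begin{proof}
By linearity we may replace $Z_m$ by a single $Z(\gamma,g)$. By Lemma~\ref{lem:cycles}(ii) and \eqref{eq:res}, the residue divisor of its pullback is defined over $\Qab$ and has coefficients in $\Qab$. So the coefficients are constant on the orbits of $\operatorname{Gal}(\Qb/\Qab)$. The product of the values of $u_i$ over an orbit is a unit of $\Qab$, by Lemma~\ref{lem:siegel}(iii). The second assertion is Lemma~\ref{lem:siegel}(i).
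\end{proof}

\subsection{The $p$-adic logarithm}

\begin{proposition}\label{prop:logp}
As $m\to\infty$, we have $\log_pw_m-(T^{(m)}Z)^{\mathrm{ord}}(\cE(\sigma))\to0$.
\end{proposition}

\begin{proof}
Both terms are sums over the residue divisor of $\iota^*Z_m$. We divide its points $(E,C)$ into three Galois-stable classes, according to their images at level $\Gamma_{2n}$.

\emph{Ordinary points with $C[p^{2n}]$ multiplicative.} These contribute equally to the two terms, by Lemma~\ref{lem:siegel}(iv).

\emph{The other ordinary points.} Here the connected part of $C$ has order $p^d$ with $d<2n$. On each of the finitely many proper curves making up $Z$, the residue is bounded, and the slope is bounded above and below, in the $p$-adic metrics given by the integral model. The map $\pi_2^*\cL\to\pi_1^*\cL$ is integral, so the numerator of \eqref{eq:res} is bounded independently of $m$. In Serre--Tate coordinates, the derivative of $\pi_2$ has valuation $2d-m$ in the first variable and $0$ in the second. So the slope $\bar\lambda/\lambda$ has valuation at most $4n-m+O(1)$. Hence $c(\gamma)\to0$ uniformly.

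As $\cE(\sigma)$ is bounded, the contribution to the second term tends to zero. For the first, choose a finite extension $L/\Qp$, independent of $m$, over which $Z$ and the $u_i$ are defined, and which contains the coefficients of $Z$ and all quadratic extensions of $\Qp$. Then $c(\gamma)\in L$, so the coefficients of the residue divisor are constant on $\operatorname{Gal}(\Qb_p/L)$-orbits. The sum of $\log_pu_i$ over an orbit lies in the bounded set $\log_pL^\times$. So this contribution also tends to zero.

\emph{Supersingular points.} We show that these contribute exactly zero to $w_m$ if $m\ge4n$. We may replace $Z_m$ by its trace to $Y_{2n}$. Scale each $\gamma=\stbt abcd$ to be primitive in $M_2(\Zp)$. There is a coset $h\in K_0(\fp^{2n})/K_0(\fp^m)$ with $\gamma hd_m\in p^\ZZ\GL_2(\Zp)$ if and only if
\begin{equation}\label{eq:pos}
 v_p(\det\gamma)=m,\qquad a\equiv c\equiv0\pmod{p^{2n}},
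\end{equation}
and the coset is then unique. Let $\delta=\stbt1{1/p}01$, which lies in the level group away from $p$. By Lemma~\ref{lem:cycles}(iv), only those $\gamma$ satisfying \eqref{eq:pos} occur; and if both $\gamma$ and $\delta\gamma\delta^{-1}$ satisfy it, they have the same coefficient.

Suppose $\gamma$ satisfies \eqref{eq:pos} and $z_\gamma$ is supersingular. Then $p$ does not split in $\QQ[\gamma_0]$, so the eigenvalues of $\gamma$ are conjugate over $\Qp$. Thus $v_p(\operatorname{tr}\gamma)\ge m/2\ge2n$. It follows in turn that $p^{2n}\mid d$, that $b$ is a unit, and that $p^{4n}\mid c$. So
\[ \delta\gamma\delta^{-1}=\begin{pmatrix}a+c/p&b+(d-a)/p-c/p^2\\c&d-c/p\end{pmatrix} \]
also satisfies \eqref{eq:pos}. Now $\delta$ normalises $\Gamma_{2n}\cap\Gamma_1(p)$. We have shown that the supersingular part of the residue divisor, pulled back to this level, is invariant under $z\mapsto z+1/p$. So $u_\sigma$ vanishes on it, by Lemma~\ref{lem:siegel}(ii).
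\end{proof}

\section{The factorisation formula}

\subsection{The main theorem}

\begin{theorem}\label{thm:main}
Let $p\ge5$ be split in the real quadratic field $F$. Let $f$ be a non-CM newform of weight $k\ge2$ and level prime to $p$, ordinary at $p$, and let $\Pi$ be its base change to $F$. Then there is a constant $c\in\Qb^\times$ such that
\[ \LpAs(\Pi)(\sigma)=c\cdot P(\sigma)\cdot L_p(\Sym^2f)(\sigma x^{k-1})\cdot\zeta_p(\eta)(\sigma) \]
on the whole of $\cW$. In particular, the basis $\nu$ can be chosen so that $c=1$.
\end{theorem}

\begin{proof}
We write $w_m(\sigma)$ to show the dependence on the test character. By Propositions~\ref{prop:zeta} and~\ref{prop:unit},
\begin{equation}\label{eq:key}
 \log_\infty w_m(\sigma)=\kappa\,\alpha^m\bigl(1-(\beta/\alpha)^{m+1-2n}\bigr)\Lambda(\sigma)\,\log_\infty\xi(\sigma),
\end{equation}
where $\kappa\ne0$ depends on neither $m$ nor $\sigma$.

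The function $P$ vanishes at only finitely many test characters. So we can choose three test characters $\sigma_i=x\chi_i^{-1}$, with distinct $\chi_i$, such that $\Lambda(\sigma_i)\ne0$. The elements $\xi(\sigma_i)$ are non-zero and lie in distinct Galois eigenspaces of $\cU$, so they are linearly independent. Applying Lemma~\ref{lem:transc}(ii) to \eqref{eq:key} for one large $m$, we see that $\kappa$ is algebraic.

By Lemma~\ref{lem:transc}(i), the identity \eqref{eq:key} therefore comes from an identity in $\cU$:
\[ w_m(\sigma)=\kappa\,\alpha^m\bigl(1-(\beta/\alpha)^{m+1-2n}\bigr)\Lambda(\sigma)\,\xi(\sigma). \]
Apply $\log_p$, divide by the unit $\alpha^m$, and let $m\to\infty$. By Proposition~\ref{prop:logp} and \eqref{eq:xi},
\[ \alpha^{-m}(T^{(m)}Z)^{\mathrm{ord}}(\cE(\sigma))\longrightarrow\kappa\,\Lambda(\sigma)\,\zeta_p(\eta)(\sigma). \]
Corollary~\ref{cor:padic} now gives the required formula at every test character, with
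\[ c=\kappa\cdot\frac{1-\beta/\alpha}{1-\beta/(p\alpha)}. \]
The numerator is non-zero because $\beta$ is not a $p$-adic unit, and the denominator because $\beta/\alpha$ has complex absolute value $1$. Both sides of the formula are quotients of measures, so they agree on all of $\cW$.
\end{proof}

\subsection{Application to non-vanishing}

Since $\Pi$ has no critical Asai values, the construction of $\LpAs(\Pi)$ does not show that it is non-zero, nor that the bad Euler factors can be removed from it. Both follow from the theorem.

\begin{corollary}
In the setting of Theorem~\ref{thm:main}, the quotient $\LpAs(\Pi)/P$ is a measure. It is non-zero at every test character, and hence on every component of $\cW$.
\end{corollary}

\begin{proof}
If $\eta\ne1$, then both $L_p(\Sym^2f)$ and $\zeta_p(\eta)$ are measures. If $\eta=1$, then $\zeta_p(\eta)$ has simple poles at $\sigma=1$ and $\sigma=x$, which are cancelled by the exceptional zeros of $L_p(\Sym^2f)$ at $x^{k-1}$ and $x^k$ \cite[\S2.3]{LZ19}. At a test character the values \eqref{eq:sym} are non-zero, and so is $\log_p\xi(\sigma)$, by Brumer's theorem \cite[\S5.5]{Was97}.
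\end{proof}

\begin{thebibliography}{GLZb}

\bibitem[Asa77]{Asa77} T.~Asai, \emph{On certain Dirichlet series associated with Hilbert modular forms and Rankin's method}, Math. Ann. \textbf{226} (1977).

\bibitem[BP22]{BP22} G.~Boxer and V.~Pilloni, \emph{Higher Hida and Coleman theories on the modular curve}, \'Epijournal G\'eom. Alg\'ebrique \textbf{6} (2022).

\bibitem[BS25]{BS25} K.~B\"uy\"ukboduk and R.~Sakamoto, \emph{On the Artin formalism for triple product $p$-adic $L$-functions}, arXiv:2501.06541.

\bibitem[DP25]{DP25} B.~Das and A.~Pal, \emph{(Algebraic) $p$-adic Artin formalism of twisted triple product Galois representations over real quadratic fields}, arXiv:2503.07542.

\bibitem[Das16]{Das16} S.~Dasgupta, \emph{Factorization of $p$-adic Rankin $L$-series}, Invent. Math. \textbf{205} (2016).

\bibitem[Fli88]{Fli88} Y.~Flicker, \emph{Twisted tensors and Euler products}, Bull. Soc. Math. France \textbf{116} (1988).

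\bibitem[FH94]{FH94} Y.~Flicker and J.~Hakim, \emph{Quaternionic distinguished representations}, Amer. J. Math. \textbf{116} (1994).

\bibitem[FM06]{FM06} J.~Funke and J.~Millson, \emph{Cycles with local coefficients for orthogonal groups and vector-valued Siegel modular forms}, Amer. J. Math. \textbf{128} (2006).

\bibitem[Gro80]{Gro80} B.~Gross, \emph{On the factorization of $p$-adic $L$-series}, Invent. Math. \textbf{57} (1980).

\bibitem[GLZa]{GLZa} G.~Grossi, D.~Loeffler and S.~L.~Zerbes, \emph{$p$-adic Asai $L$-functions for quadratic Hilbert eigenforms}, arXiv:2307.07004.

\bibitem[GLZb]{GLZb} G.~Grossi, D.~Loeffler and S.~L.~Zerbes, \emph{Asai--Flach classes and $p$-adic $L$-functions}, arXiv:2309.07536.

\bibitem[Har90]{Har90} M.~Harris, \emph{Period invariants of Hilbert modular forms, I}, Lecture Notes in Math. \textbf{1447}, Springer, 1990.

\bibitem[Kat76]{Kat76} N.~Katz, \emph{$p$-adic interpolation of real analytic Eisenstein series}, Ann. of Math. \textbf{104} (1976).

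\bibitem[KL81]{KL81} D.~Kubert and S.~Lang, \emph{Modular units}, Springer, 1981.

\bibitem[LW20]{LW20} D.~Loeffler and C.~Williams, \emph{$p$-adic Asai $L$-functions of Bianchi modular forms}, Algebra Number Theory \textbf{14} (2020).

\bibitem[LZ19]{LZ19} D.~Loeffler and S.~L.~Zerbes, \emph{Iwasawa theory for the symmetric square of a modular form}, J. Reine Angew. Math. \textbf{752} (2019).

\bibitem[LZ25]{LZ25} D.~Loeffler and S.~L.~Zerbes, \emph{Poles of $p$-adic Asai $L$-functions and distinguished representations}, arXiv:2501.11472.

\bibitem[Oda77]{Oda77} T.~Oda, \emph{On modular forms associated with indefinite quadratic forms of signature $(2,n-2)$}, Math. Ann. \textbf{231} (1977).

\bibitem[Roy92]{Roy92} D.~Roy, \emph{Matrices whose coefficients are linear forms in logarithms}, J. Number Theory \textbf{41} (1992).

\bibitem[TX16]{TX16} Y.~Tian and L.~Xiao, \emph{$p$-adic cohomology and classicality of overconvergent Hilbert modular forms}, Ast\'erisque \textbf{382} (2016).

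\bibitem[Was97]{Was97} L.~Washington, \emph{Introduction to cyclotomic fields}, 2nd ed., Springer, 1997.

\bibitem[Zag75]{Zag75} D.~Zagier, \emph{Modular forms associated to real quadratic fields}, Invent. Math. \textbf{30} (1975).

\bibitem[Zag77]{Zag77} D.~Zagier, \emph{Modular forms whose Fourier coefficients involve zeta-functions of quadratic fields}, Lecture Notes in Math. \textbf{627}, Springer, 1977.

\end{thebibliography}

\end{document}
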